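\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{OpenP}[theorem]{Open problem}
\def\div{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\nl}[1]{\llbracket #1\rrbracket}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}
\title[Remote shape tracking of water waves and bubbles]{Remote shape tracking of water waves and bubbles\\ in a perfect incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
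We study the irrotational motion of a perfect incompressible fluid bounded by a fixed wall and by a free boundary with surface tension, in any dimension $d\geq2$. This covers periodic gravity-capillary waves over an arbitrary bottom, overhanging or not, and bubbles in a closed tank. The control is the normal velocity on an arbitrarily small open part of the wall, with zero total flux. We prove that the free boundary and the trace of the velocity potential can be made to follow simultaneously, with any accuracy in any $C^k$ norm, any smooth prescribed evolution which preserves the volume. In particular the full nonlinear water-wave system is globally approximately controllable, in arbitrarily short time, by a submerged wave-maker. We also prove that exact controllability fails. This carries the remote tracking of rigid bodies due to Glass, Kolumb\'an and Sueur over to objects with infinitely many degrees of freedom. The proof reads the Bernoulli law as a Hamilton--Jacobi equation, quadratic in the normal velocity, whose source term is prescribed by a fast vibration of the surface. This vibration is then produced from the wall by harmonic approximation and a Nash--Moser argument.
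\end{abstract}
\maketitle

\section{Presentation of the model: the ``Euler + free boundary'' system}

This paper deals with a perfect incompressible fluid, of density $1$, which is bounded partly by a fixed wall and partly by a free boundary. Let $d\geq2$ and let $\E$ be either $\R^d$ or $\T^{d-1}\times\R$, where $\T=\R/2\pi\mathbb Z$. The wall is a non-empty compact smooth hypersurface $\Gamma$ of $\E$ without boundary. The free boundary is parametrized by a non-empty compact manifold $M$ of dimension $d-1$, without boundary and not necessarily connected.

A smooth embedding $X:M\to\E\setminus\Gamma$ is called \emph{admissible} if $\Gamma\cup X(M)$ is the boundary of a bounded connected open set $F(X)$ lying locally on one side of it. The set $F(X)$ is the fluid domain and $S=X(M)$ is the free boundary. The two main examples are the following.
\begin{itemize}
\item $\E=\T^{d-1}\times\R$, $\Gamma$ is the bottom of a periodic ocean and $S$ is its surface, which need not be a graph.
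\item $\E=\R^d$, $\Gamma$ is the boundary of a tank and $S$ is the boundary of finitely many bubbles.
\end{itemize}
We write $n$ for the unit normal pointing out of the fluid and $\kappa=\div_S n$ for the mean curvature. Functions on $S$ are identified with functions on $M$ by means of $X$. When $X$ depends on time we write $F(t)$ and $S(t)$, and $V:=\partial_tX\cdot n$ is the normal velocity of $S(t)$.

The fluid velocity is a gradient $\nabla\phi$. The body force derives from a potential $U\in C^\infty(\E)$, for instance $U=\mathsf g x_d$ for gravity. The pressure outside the fluid is constant and the coefficient of surface tension is $\sigma>0$. The Euler equations then reduce to
\begin{alignat}{2}
\Delta\phi&=0&\quad&\text{in }F(t),\label{lap}\\
V&=\partial_n\phi&&\text{on }S(t),\label{kin}\\
\partial_t\phi+\tfrac12|\nabla\phi|^2+U+\sigma\kappa&=c(t)&&\text{on }S(t).\label{ber}
\end{alignat}
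The function $c$ has no physical meaning, as it can be changed at will by adding a function of time to $\phi$. We denote by $\psi:=\phi\circ X$ the trace of the potential on the free boundary.

\section{Boundary conditions on the wall}

Our aim is to shape the free boundary without touching it. Let $\Sigma$ be a non-empty open subset of $\Gamma$. As in \cite{GKS2} the control takes its values in
\[
\mathcal C:=\Big\{g\in C_c^\infty(\Sigma)\ :\ \int_\Sigma g\,{\rm d}s=0\Big\},
\]
the fluid which enters carries no vorticity, and the rest of the wall is impermeable:
\begin{equation}\label{wall}
\partial_n\phi=g(t,\cdot)\quad\text{on }\Gamma .
\end{equation}
Since $g$ has zero mean, the volume $|F(t)|$ is constant.

A \emph{smooth solution} on $[0,T]$ is a smooth curve $X$ of admissible embeddings, together with a function $\phi$ which is smooth on the closure of the space-time fluid domain, such that \eqref{lap}--\eqref{wall} hold for some $c$. Its \emph{state} at time $t$ is the pair $(S(t),\psi(t))$, where $\psi(t)$ is taken up to an additive constant. The state and $g(t)$ determine the velocity in the whole of $F(t)$.

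\section{Main results: shape tracking by a remote control}

Glass, Kolumb\'an and Sueur proved in \cite{GKS2} that rigid bodies in a planar perfect fluid can be made to follow any smooth collision-free motion by a control of the form \eqref{wall}. We ask the same question when the immersed object is free to deform. The answer is that every curve of states of constant volume, however unrelated to the equations, is a uniform limit of controlled solutions.

\begin{theorem}\label{main}
Let $T>0$, let $\bar X$ be a smooth curve of admissible embeddings on $[0,T]$ such that $|F(\bar X(t))|$ is constant, and let $\bar\psi\in C^\infty([0,T]\times M)$. For any $k\in\N$ and $\varepsilon>0$ there are a finite dimensional subspace $\mathcal E$ of $\mathcal C$ and a control $g\in C_c^\infty((0,T);\mathcal E)$ with the two following properties.
\begin{enumerate}[1)]
\item The system \eqref{lap}--\eqref{wall} has a smooth solution on $[0,T]$ such that $X(0)=\bar X(0)$, $\psi(0)=\bar\psi(0)$ and
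\begin{equation}\label{track}
\sup_{t\in[0,T]}\Big(\|X(t)-\bar X(t)\|_{C^k(M)}+\|\psi(t)-\bar\psi(t)\|_{C^k(M)}\Big)\leq\varepsilon .
\end{equation}
\item Any smooth solution with the same control and the same initial state has the same free boundary and the same velocity field.
\end{enumerate}
\end{theorem}

There is no smallness assumption, no lower bound on $T$ and no geometric condition on $\Sigma$. The global existence of the controlled solution is part of the conclusion. Since the control is off near $t=0$ and $t=T$, we obtain at once the following controllability result.

\begin{corollary}\label{cor-app}
Let $X_0$ and $X_1$ be joined by a smooth path of admissible embeddings of constant volume, and let $\psi_0,\psi_1\in C^\infty(M)$. For any $T>0$, $k\in\N$ and $\varepsilon>0$, some control in $C_c^\infty((0,T);\mathcal C)$ drives the state $(X_0,\psi_0)$, in time $T$, to within $\varepsilon$ of $(X_1,\psi_1)$ in $C^k(M)$.
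\end{corollary}

The hypothesis cannot be weakened, because a solution is itself such a path. For surfaces which are graphs over $\T^{d-1}$ it only says that the two mean heights agree. Thus any smooth periodic wave can be brought almost to rest, or almost turned into any other wave with the same mean height, as fast as one likes. The word ``almost'' cannot be removed, even if the whole wall is used.

\begin{theorem}\label{noexact}
Fix $T>0$, a smooth initial state and an admissible surface $S_1$. The set of $\psi_1\in C^\infty(S_1)$ such that $(S_1,\psi_1)$ is the state at time $T$ of a smooth solution, for some $g\in C^\infty([0,T]\times\Gamma)$ with zero mean at each time, is meagre in $C^\infty(S_1)$.
\end{theorem}

On the other hand, if one may also apply a pressure on a part of the surface, then the local theorem of Alazard, Baldi and Han-Kwan \cite{ABH} becomes global.

\begin{corollary}\label{cor-ex}
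Let $\E=\T\times\R$, $\Gamma=\{x_2=-\mathsf h\}$, $U=\mathsf gx_2$ with $\mathsf g,\mathsf h>0$, and $\sigma=1$. Let $T>0$ and let $\omega\subset\T$ be open and non-empty. Any two smooth states whose surfaces are graphs with zero mean can be joined exactly in time $T$. One uses a control \eqref{wall} during the first and last thirds of $[0,T]$, and an exterior pressure supported in $\omega$ during the middle third.
\end{corollary}

Let us place these statements in context.

\medskip\noindent
\textbf{Comparison with the tracking of rigid bodies.}
The result of \cite{GKS2}, which builds on \cite{GKS1}, concerns finitely many degrees of freedom; see also \cite{Kol} for Stokes flows and \cite{AHY} for point vortices. It is exact, it uses a feedback law and it allows vorticity, so it is not contained in Theorem~\ref{main}. The idea which we take from it is that the quadratic term of the Bernoulli law can produce arbitrary forces. For a rigid body it is enough to prescribe a total force and a torque, and the term containing the time derivative of the control is removed by finitely many orthogonality conditions. For a free boundary the pressure has to be balanced at every point, and we remove this term by averaging instead.

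\medskip\noindent
\textbf{Earlier results on the control of water waves.}
For the nonlinear equations, exact controllability of small gravity-capillary waves was proved in \cite{ABH} in two dimensions. It was extended by Zhu \cite{Zhu} to three dimensions under a geometric control condition, and by Haus and Pasquali \cite{HP} to variable bottoms and constant vorticity. These results are local near the rest state, and the control is a pressure applied on the free surface itself. Wave-makers acting from the wall have been studied for the linearized equations \cite{RR,Mot,STW}. Related nonlinear results are Coron's theorem on a tank of shallow water \cite{CorTank} and Alazard's boundary observability inequality \cite{Al}. To our knowledge, Corollary~\ref{cor-app} is the first controllability result for the full water-wave system with large data, and the first one with a control located on the wall.

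\medskip\noindent
\textbf{Comparison with Lagrangian controllability.}
Glass and Horsin \cite{GH1,GH2} showed how to move approximately a given set of particles inside a perfect fluid. Their use of Runge's theorem, which goes back in this subject to Coron \cite{Cor96}, is also ours. Their surfaces are passive, however, and only have to satisfy \eqref{kin}. Here the dynamic condition \eqref{ber} must hold as well, and exactly.

\medskip\noindent
\textbf{A method based on vibrations.}
In terms of $\psi$ and $V$, the Bernoulli law is a Hamilton--Jacobi equation with source term $\frac12V^2$. A vibration of amplitude $\rho$ and frequency $1/\rho$ hardly displaces the surface, but it changes the mean of $V^2$ by a quantity of order one, which we can choose. In particular \eqref{track} does not hold for the time derivatives. This is the mechanism of Kapitza's pendulum. It is used in control theory for moving constraints \cite{BR}, and it is close to the convexification of \cite{AS}. The vibrating solution may be very unstable. This does no harm because the surface tension keeps the problem well posed and the accuracy of the harmonic approximation is chosen last. The resulting control is very large, and we make no claim about its cost.

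\section{Organisation of the proofs}

Section~\ref{sec-dec} introduces virtual controls, which are arbitrary potentials placed next to the free boundary. Section~\ref{sec-stab} shows that solutions are stable under perturbations of the virtual control. In Section~\ref{sec-vib} we track the target by means of a virtual control. In Section~\ref{sec-ex} we replace the latter by a control on $\Sigma$, which gives the first part of Theorem~\ref{main}. The remaining statements are proved in Section~\ref{sec-un}, and Section~\ref{sec-com} contains some final comments.

\section{Decomposition of the potential according to the state and the control}\label{sec-dec}

\subsection{Virtual controls}
Fix $g_*\in C_c^\infty(\Sigma)$ with $\int g_*\,{\rm d}s=1$. Let $X$ be admissible, let $\psi\in C^\infty(M)$, and let $\theta$ be any smooth function near $S$, harmonic or not. We set $\phi:=\theta+\phi_f$, where
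\begin{equation}\label{dec}
\Delta\phi_f=0\ \text{ in }F,\qquad \phi_f=\psi-\theta\ \text{ on }S,\qquad \partial_n\phi_f=j\,g_*\ \text{ on }\Gamma,\qquad j:=\int_S\partial_n\theta\,{\rm d}s .
\end{equation}
When $\theta=0$ we write $N\psi:=\partial_n\phi_f|_S$. The Dirichlet--Neumann operator $N$ is symmetric and non-negative on $L^2(S)$. Its kernel consists of the constants, since $F$ is connected.

A curve $(X,\psi)$ is a \emph{virtual solution}, with \emph{virtual control} $\theta(t,x)$, if this function $\phi$ satisfies \eqref{kin} and \eqref{ber} with $c=0$. It is a \emph{free solution} if $\theta=0$. The notion only involves the values of $\theta(t,\cdot)$ near $S(t)$. The choice of $j$ gives $\int_S\partial_n\phi\,{\rm d}s=0$, so virtual solutions preserve the volume. The link with the true system is as follows.

\begin{lemma}\label{true}
Assume that $\theta(t)$ coincides near $S(t)$ with a function $\theta^\sharp(t)$ which is harmonic in $F(t)$ and smooth in $(t,x)$ up to the boundary. Let $g^\sharp:=\partial_n\theta^\sharp|_\Gamma$. Then a smooth curve $(X,\psi)$ is a virtual solution if and only if it comes from a solution of \eqref{lap}--\eqref{wall} with $c=0$ and
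\[
g=g^\sharp-\Big(\int_\Gamma g^\sharp\,{\rm d}s\Big)g_* .
\]
\end{lemma}

\begin{proof}
The divergence theorem gives $j=-\int_\Gamma g^\sharp\,{\rm d}s$. Hence $\theta^\sharp+\phi_f$ is the harmonic function with trace $\psi$ on $S$ and normal derivative $g$ on $\Gamma$.
\end{proof}

\subsection{The equations near a reference motion}\label{chart}
Throughout the paper $\beta\in C_c^\infty((-2,2);[0,1])$ is equal to $1$ on $[-1,1]$. Let $X_*$ be a smooth curve of admissible embeddings on $[0,T]$, with normal $n_*$ and fluid domain $F_*(t)$. For some $r_0>0$, the map
\[
\Phi(t,m,r):=X_*(t,m)+r\,n_*(t,m),\qquad m\in M,\quad |r|\leq r_0,
\]
gives coordinates on a tube which does not meet $\Gamma$. We also regard the signed distance $r$ as a function of $(t,x)$. Let $\mathcal K\subset\E$ be a compact smooth domain whose interior contains all these tubes and all the sets $\overline{F_*(t)}$. Put $\beta_0(r):=\beta(3r/r_0)$ and choose $r_1<r_0/3$ with $r_1\|\beta_0'\|_\infty<1/2$. We consider the admissible embeddings $X=\Phi(t,\cdot,\eta)$ with $\|\eta\|_\infty<r_1$.

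For a covector $(p,z)$ at $(m,r)$, let $\xi\in\R^d$ be the corresponding Euclidean vector and set
\[
H(t,m,r,p,z):=\tfrac12|\xi|^2-\partial_t\Phi\cdot\xi+U(\Phi).
\]
If $\tilde\phi:=\phi\circ\Phi$, then $\partial_t\phi+\frac12|\nabla\phi|^2+U=\partial_t\tilde\phi+H(t,m,r,d_m\tilde\phi,\partial_r\tilde\phi)$. Moreover $(H_p,H_z)$ are the components of $\nabla\phi-\partial_t\Phi$ in the coordinates $(m,r)$. On the surface $r=\eta$ we put
\[
Z:=\partial_r\tilde\phi,\qquad b:=H_p,\qquad W:=H_z-b\cdot d\eta ,
\]
where $H$ and its derivatives are evaluated at $(t,m,\eta,d\psi-Z\,d\eta,Z)$. Then $b$ is a vector field on $M$, and $(X,\psi)$ is a virtual solution if and only if
\begin{equation}\label{zak}
\partial_t\eta=W,\qquad \partial_t\psi=ZW-H-\sigma\kappa .
\end{equation}
We abbreviate this system as $\partial_ty=\mathfrak F(t,y,\theta)$, with $y=(\eta,\psi)$.

It is convenient to solve \eqref{dec} in the fixed domain $\mathcal D:=F_*(0)$. Extend the isotopy $X_*$ to diffeomorphisms from $\overline{\mathcal D}$ onto $\overline{F_*(t)}$, equal to the identity near $\Gamma$, and compose them with $(m,r)\mapsto(m,r+\beta_0(r)\eta(m))$. The Laplace equation in $F(X)$ becomes $\div(B\nabla v)=0$ in $\mathcal D$, where the positive definite matrix $B$ is a smooth function of $(t,x,\eta,d\eta)$. We identify $\partial\mathcal D\setminus\Gamma$ with $M$. There $\partial_n$ becomes $J^{-1}n_0\cdot B\nabla$, where $n_0$ is the normal to $\mathcal D$ and $J>0$ is the density of the surface measure.

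\section{Stability with respect to the virtual control}\label{sec-stab}

For a compact manifold $\mathcal N$ and $i\in\{0,1\}$, let $\X^i(\mathcal N):=C^i([0,T];C^\infty(\mathcal N))$. We grade this space by the norms $|\cdot|_k$ of $C^i([0,T];C^k(\mathcal N))$. Solutions of \eqref{zak} are taken in $\X^1(M)^2$, with $\|\eta\|_\infty<r_1$, and virtual controls in $\X^1(\mathcal K)$. The goal of this section is the following result.

\begin{proposition}\label{stab}
\begin{enumerate}[(i)]
\item Two solutions of \eqref{zak} with the same virtual control and the same initial value coincide.
\item For $\theta=0$ and any smooth initial value, \eqref{zak} has a solution for a short time.
\item Let $y^0$ be a solution on $[0,T]$ with virtual control $\theta^0$. For all $(y(0),\theta)$ in a neighbourhood of $(y^0(0),\theta^0)$ in $C^\infty(M)^2\times\X^1(\mathcal K)$ there is a solution $y$ on $[0,T]$, and it depends continuously on these data. For each $k$ there are $k'$ and $C$ such that, in a smaller neighbourhood,
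\[
|y-y^0|_k\leq C\big(\|y(0)-y^0(0)\|_{C^{k'}}+|\theta-\theta^0|_{k'}\big).
\]
\end{enumerate}
Solutions are smooth in time when $\theta$ is.
\end{proposition}

Without control, local well-posedness is well known \cite{BG,MZ,SZ}. The dependence on $\theta$ is the point which we need, so we give a proof. It follows the strategy of Lannes \cite{Lan}, based on Alinhac's good unknown and on the Nash--Moser theorem.

We use Hamilton's terminology \cite{Ham}. The spaces $C^\infty(\mathcal N)$, and hence the spaces $\X^i(\mathcal N)$, are tame. Nonlinear differential operators, compositions, and inverses of elliptic boundary value problems are smooth tame maps \cite[Sections II.2 and II.3.3]{Ham}. By the last paragraph of Section~\ref{chart}, $\mathfrak F$ is therefore a smooth tame function of $(t,y,\theta)$.

\subsection{The linearized system}
Let $\mathfrak p=(y,\theta)\in\X^1(M)^2\times\X^1(\mathcal K)$, with $\|\eta\|_\infty<r_1$. We do not assume that $y$ is a solution. We write $\|\cdot\|_s$ for the norm of $H^s(M)$.

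\begin{lemma}\label{lin}
For $e\in\X^0(M)^2$ and $\dot y^0\in C^\infty(M)^2$, the problem
\[
\partial_t\dot y-\partial_y\mathfrak F(t,y,\theta)\dot y=e,\qquad\dot y(0)=\dot y^0,
\]
has a unique solution $\dot y\in\X^1(M)^2$. It satisfies
\begin{equation}\label{basic}
\|\dot y(t)\|_0\leq C\Big(\|\dot y^0\|_1+\int_0^t\|e\|_1\Big).
\end{equation}
Locally uniformly in $\mathfrak p$, there is $k_0$ such that for all $k$,
\begin{equation}\label{tame}
|\dot y|_k\leq C_k\big(|(e,\dot y^0)|_{k+k_0}+|\mathfrak p|_{k+k_0}\,|(e,\dot y^0)|_{k_0}\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The good unknown.} A dot denotes a variation in the direction $\dot y=(\dot\eta,\dot\psi)$, with $\theta$ fixed. Define $\ell>0$ by $\nabla(r-\eta)=\ell n$ on $S$, and set
\[
\zeta:=\dot\eta/\ell,\qquad\chi:=\dot\psi-Z\dot\eta,\qquad D:=\partial_t+b\cdot d .
\]
Then $\zeta$ is the normal displacement of $S$. The variation $\dot\phi$ is harmonic, it equals $\chi$ on $S$, and its normal derivative on $\Gamma$ is $g_*\int_S\zeta\,\Delta\theta\,{\rm d}s$. Hence
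\[
\partial_n\dot\phi=N\chi+\varpi\int_S\zeta\,\Delta\theta\,{\rm d}s\quad\text{on }S,
\]
where $\varpi$ is the normal derivative on $S$ of the harmonic function which vanishes on $S$ and has Neumann data $g_*$ on $\Gamma$.

The quantity $W$ is the value of $(\nabla\phi-\partial_t\Phi)\cdot\nabla(r-\eta)$ at $r=\eta$. Varying in turn $\phi$, $d\eta$ and the point of evaluation, we get
\[
\dot W=\ell\,\partial_n\dot\phi-b\cdot d\dot\eta+c_0\dot\eta
\]
for some coefficient $c_0$. Next, the variation of $d\psi-Z\,d\eta$ is $d\chi+\dot\eta\,dZ-\dot Z\,d\eta$, so that
\[
\dot H=(H_r+b\cdot dZ)\dot\eta+b\cdot d\chi+W\dot Z .
\]
The term $W\dot Z$ cancels in the variation of $ZW-H$. The linearized equations are thus equivalent to
\[
e_1=D\dot\eta-c_0\dot\eta-\ell\,\partial_n\dot\phi,\qquad e_2-Ze_1=D\chi+(DZ+H_r)\dot\eta+\sigma\dot\kappa .
\]
Finally $\dot\kappa=-\Delta_S\zeta$ up to a multiple of $\zeta$. Let $\Pi$ be the mean value on $S$, and put $A:=N+\Pi$ and $L:=1-\sigma\Delta_S$. Both operators are symmetric and positive definite for the scalar product $\langle\cdot,\cdot\rangle$ of $L^2(S(t))$. We arrive at
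\begin{equation}\label{sys}
D\zeta=A\chi+R_1+f_1,\qquad D\chi=-L\zeta+R_2+f_2,
\end{equation}
where $f_1=e_1/\ell$, $f_2=e_2-Ze_1$ and, for some coefficients $c_1$ and $c_2$,
\[
R_1=c_1\zeta+\varpi\langle\Delta\theta,\zeta\rangle-\Pi\chi,\qquad R_2=c_2\zeta .
\]
We define one more coefficient $\varrho$ by the identity $\frac{d}{dt}\langle f,1\rangle=\langle Df+\varrho f,1\rangle$.

\medskip
\emph{Step 2. Bounds for $A$ and $L$.} Fix $l\in\N$ and $K:=3l+1$. All the coefficients met above and below are tame functions of $\mathfrak p$. So, in a neighbourhood of a given point, there is $k_1$ such that $|\mathfrak p|_{k_1}$ is bounded and the norms of the coefficients in $C^0([0,T];C^{i+2})$ are at most $C_i(1+|\mathfrak p|_{i+k_1})$. Set
\[
\lambda:=(1+|\mathfrak p|_{K+k_1})^{1/K}.
\]
By interpolation these norms are $O(\lambda^i)$ for $0\leq i\leq K$. The constants hidden in $\lesssim$ will depend only on $K$ and on the neighbourhood.

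With a fixed Laplacian $\Delta_0$ on $M$, put $\nl f_s:=\|(\lambda^2-\Delta_0)^{s/2}f\|_0$. These norms form an interpolation scale, uniformly in $\lambda$. For $0\leq s'<s$ and $\iota>0$,
\begin{equation}\label{absorb}
\lambda^{s-s'}\nl f_{s'}\leq\iota\,\nl f_s+C_\iota\lambda^s\|f\|_0 .
\end{equation}
Multiplication by a coefficient is bounded for $\nl\cdot_s$ when $|s|\leq K+2$, by Leibniz' rule, duality and interpolation. We claim that for $0\leq s\leq K$,
\begin{align}
\nl{Af}_s+\nl{[D,A]f}_s&\lesssim\nl f_{s+1},&\nl{Lf}_s+\nl{[D,L]f}_s&\lesssim\nl f_{s+2},\label{up}\\
\nl f_{s+1}&\lesssim\nl{Af}_s+\lambda^{s+1}\|f\|_0,&\nl f_{s+2}&\lesssim\nl{Lf}_s+\lambda^{s+2}\|f\|_0.\label{low}
\end{align}
The operators $\Pi$ and $[D,\Pi]$ take their values in the constants and cause no trouble. We treat $N$. The case of the differential operator $L$ is similar and simpler.

On $\mathcal D$ we write $\nl G_i:=\|G\|_{H^i}+\lambda^i\|G\|_{L^2}$. Suppose that $Q=B\nabla v+G$ is divergence free and that $Q\cdot n_0=0$ on $\Gamma$. In the usual proof of elliptic regularity, $i'$ derivatives falling on $B$ cost at most $\lambda^{i'}$, and the corresponding terms are absorbed by interpolation. This gives, for integers $0\leq i\leq K+1$,
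\begin{equation}\label{ell}
\nl{\nabla v}_i\lesssim\nl G_i+\lambda^i\|\nabla v\|_{L^2}+\min\big(\|v\|_{i+1/2},\ \|Q\cdot n_0\|_{i-1/2}\big),
\end{equation}
where the last two norms are taken on $M$. We also have $\|\nabla v\|_{L^2}\lesssim\|G\|_{L^2}+\|v\|_{1/2}$ and, by the trace theorems, $\nl{Q\cdot n_0}_{i-1/2}\lesssim\nl Q_i$.

Take $G=0$ and $v=f$ on $M$. We obtain $\nl{Nf}_{i-1/2}\lesssim\nl{\nabla v}_i\lesssim\nl f_{i+1/2}$. For the commutator, extend $b$ to a vector field on $\mathcal D$ vanishing near $\Gamma$, and take the Lie derivative along $D$ of the flux $B\nabla v$. The result is $B\nabla Dv+B'\nabla v$, where $B'$ is a coefficient built from $B$, $DB$ and $\nabla b$. This field is divergence free, it is tangent to $\Gamma$, and its normal component on $M$ is $J(D+\varrho)Nf$. Let $v'$ be the difference between $Dv$ and the harmonic extension of $Df$. Then $v'=0$ on $M$ and
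\[
J\big([D,N]+\varrho N\big)f=(B\nabla v'+B'\nabla v)\cdot n_0 .
\]
Applying \eqref{ell} to $v'$ with $G=B'\nabla v$, we get $\nl{[D,N]f}_{i-1/2}\lesssim\nl f_{i+1/2}$. Interpolation now gives \eqref{up}. The case $i=0$ does not involve $\lambda$, and shows that $A$ and $[D,A]$ are uniformly bounded from $H^{1/2}$ to $H^{-1/2}$.

For \eqref{low}, we start from $\langle(N+\lambda)f,f\rangle\gtrsim\nl f_{1/2}^2$. This is the case $i=0$ of
\[
\nl f_{i+1/2}\lesssim\nl{(N+\lambda)f}_{i-1/2}.
\]
For $i\geq1$, the Neumann form of \eqref{ell} gives $\nl f_{i+1/2}\lesssim\nl{(N+\lambda)f}_{i-1/2}+\lambda\nl f_{i-1/2}$, and the last term is controlled by induction. Interpolating the bounds on $(N+\lambda)^{-1}$, we find $\nl f_{s+1}\lesssim\nl{Nf}_s+\lambda\nl f_s$. We conclude by \eqref{absorb}.

\medskip
\emph{Step 3. Energy estimates.} The energy
\[
\mathcal H(\zeta,\chi):=\langle L\zeta,\zeta\rangle+\langle A\chi,\chi\rangle
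\]
is equivalent to $\|\zeta\|_1^2+\|\chi\|_{1/2}^2$. If $D\zeta=A\chi+G_1$ and $D\chi=-L\zeta+G_2$, the two terms $\langle L\zeta,A\chi\rangle$ cancel in its derivative. The bounds on the commutators then yield
\begin{equation}\label{en}
\frac{d\mathcal H}{dt}\lesssim\mathcal H+\mathcal H^{1/2}\big(\|G_1\|_1+\|G_2\|_{1/2}\big).
\end{equation}
Applied to \eqref{sys}, this gives \eqref{basic} and uniqueness.

Now let $\zeta_l:=(AL)^l\zeta$ and $\chi_l:=(LA)^l\chi$. Since $(AL)^lA=A(LA)^l$ and $(LA)^lL=L(AL)^l$, this pair satisfies a system of the same form, with
\[
G_1=[D,(AL)^l]\zeta+(AL)^l(R_1+f_1),\qquad G_2=[D,(LA)^l]\chi+(LA)^l(R_2+f_2).
\]
By \eqref{up},
\[
\|G_1\|_1+\|G_2\|_{1/2}\lesssim\nl\zeta_K+\nl\chi_{K-1/2}+\lambda^K\|\chi\|_0+\nl{(f_1,f_2)}_K .
\]
Using \eqref{low} repeatedly, and absorbing the intermediate terms by \eqref{up} and \eqref{absorb}, we also have
\[
\nl\zeta_K+\nl\chi_{K-1/2}\lesssim\mathcal H(\zeta_l,\chi_l)^{1/2}+\lambda^K\big(\|\zeta\|_0+\|\chi\|_0\big).
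\]
The last term has already been estimated. Hence \eqref{en} and Gronwall's lemma give
\[
\sup_t\big(\|\zeta\|_K+\|\chi\|_{K-1/2}\big)\lesssim\sup_t\big(\|\mathfrak d\|_K+\lambda^K\|\mathfrak d\|_1\big),\qquad\mathfrak d:=(f_1,f_2,\zeta(0),\chi(0)).
\]
Recall that $\lambda^K=1+|\mathfrak p|_{K+k_1}$. The estimate \eqref{tame} follows by Sobolev's embedding, the time derivative being bounded by means of the equation.

\medskip
\emph{Step 4. Existence.} For $\nu>0$, the operator $\mathcal J:=(1+\nu AL)^{-1}$ has order $-3$, and its adjoint is $\mathcal J^*=(1+\nu LA)^{-1}$. In \eqref{sys} we replace $A\chi$ by $\mathcal JA\chi$ and $L\zeta$ by $\mathcal J^*L\zeta$. After composition with the flow of $b$, this is a linear differential equation with bounded generator in every $H^s(M)^2$, so it has a solution in $\X^1(M)^2$. The operator $\mathcal J$ commutes with $AL$, and $\langle L\zeta,\mathcal JA\chi\rangle=\langle A\chi,\mathcal J^*L\zeta\rangle$. Therefore Step~3 applies unchanged, uniformly in $\nu$. We let $\nu\to0$ and conclude by Ascoli's theorem.
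\end{proof}

\subsection{Proof of Proposition~\ref{stab}}
We use the following form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}. Consider a smooth tame map from an open subset of a tame space to a tame space. If its differential is bijective at every point, and if the family of inverses is continuous and tame, then the map is locally invertible and its local inverses are smooth tame. We apply this to
\[
\mathcal P(y,\theta):=\big(\partial_ty-\mathfrak F(t,y,\theta),\,y(0),\,\theta\big)\in\X^0(M)^2\times C^\infty(M)^2\times\X^1(\mathcal K).
\]
Lemma~\ref{lin} gives the bijectivity and the tame estimates. The continuity of the inverses follows from these estimates and from the identity $P_1^{-1}-P_2^{-1}=P_1^{-1}(P_2-P_1)P_2^{-1}$. This proves (iii), the inequality being obtained by integrating the differential of $\mathcal P^{-1}$ along a segment.

For (ii), let $y^{\rm in}$ be the initial value. On a short interval, the function $y^{\rm in}+t\,\mathfrak F(0,y^{\rm in},0)$ solves \eqref{zak} up to an error $e$ with $e(0)=0$. As $\tau\to0$, we have $(1-\beta(t/\tau))e\to e$ in $\X^0(M)^2$. So $\big((1-\beta(t/\tau))e,y^{\rm in},0\big)$ is in the range of $\mathcal P$ for small $\tau$, and this gives a solution on $[0,\tau]$.

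For (i), the difference $\dot y$ of two solutions solves the linearized system at the first one, with a Taylor remainder $e$. For some $k$ we have $\|e\|_1\leq C\|\dot y\|_k^2\leq C\|\dot y\|_{2k}\|\dot y\|_0\leq C'\|\dot y\|_0$. Then \eqref{basic} and Gronwall's lemma give $\dot y=0$. Finally, smoothness in time follows from the equation by induction. \qed

\section{Reformulation of the Bernoulli law and design of a vibration}\label{sec-vib}

\subsection{A Hamilton--Jacobi equation, quadratic in the normal velocity}
For a smooth curve $X$ of admissible embeddings and a covector $p$ on $M$, let $p^\sharp$ be the corresponding tangent vector to $S(t)$, and set
\[
h_X(t,m,p):=\tfrac12|p^\sharp|^2-\partial_tX\cdot p^\sharp-\tfrac12V^2+U\circ X+\sigma\kappa .
\]
We consider the equation
\begin{equation}\label{HJ}
\partial_t\psi+h_X(t,m,d\psi)=0 .
\end{equation}
It is local and it contains no control. With a curve $(X,\psi)$ we associate the \emph{defect} $w:=V-N\psi$.

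\begin{lemma}\label{equiv}
Every virtual solution satisfies \eqref{HJ}. Conversely, let $(X,\psi)$ be a smooth solution of \eqref{HJ} with constant volume. Then it is a virtual solution for any $\theta$ such that $\theta=0$ and $\partial_n\theta=w$ on $S(t)$.
\end{lemma}

\begin{proof}
Under \eqref{kin} we have $\nabla\phi=(d\psi)^\sharp+Vn$ on $S$. Since $\partial_t\psi=\partial_t\phi+\partial_tX\cdot\nabla\phi$, equation \eqref{ber} with $c=0$ is then the same as \eqref{HJ}. For the converse, $j=\int_S(V-N\psi)\,{\rm d}s=0$. Hence $\partial_n\phi=w+N\psi=V$, which is \eqref{kin}.
\end{proof}

The rest of this section is devoted to the following density result.

\begin{proposition}\label{vib}
Let $\bar X$, $\bar\psi$, $k$ and $\varepsilon$ be as in Theorem~\ref{main}. There is a smooth solution $(X,\psi)$ of \eqref{HJ} on $[0,T]$, with constant volume and initial value $(\bar X(0),\bar\psi(0))$, such that
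\begin{itemize}
\item its defect vanishes for $t$ near $0$ and near $T$;
\item \eqref{track} holds after adding to $\psi$ a smooth function of time which vanishes at $t=0$.
\end{itemize}
\end{proposition}

\subsection{Vibrations with zero flux}
We shall write a positive function as the sum of the squares of two functions with zero mean. This relies on a balancing argument in the spirit of Hersch \cite{Her}.

\begin{lemma}\label{bal}
Let $(\mu_t)_{t\in[0,T]}$ be a smooth family of positive smooth densities on $M$. There is a smooth map $\Upsilon$ from $[0,T]\times M$ to the unit circle of $\R^2$ such that $\int_M\Upsilon\,{\rm d}\mu_t=0$ for all $t$.
\end{lemma}

\begin{proof}
Let $f$ be a Morse function on $M$ and $Y:=(\cos f,\sin f)$. The level sets of $Y$ are negligible. On the closed unit disc, consider the convex function $z\mapsto\int|Y-z|\,{\rm d}\mu_t$. At a point $z$ of the circle, its derivative in the direction $-z$ is
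\[
-\int\frac{1-Y\cdot z}{|Y-z|}\,{\rm d}\mu_t<0 .
\]
So its minimum is attained in the open disc. There the function is smooth, and its Hessian is positive definite because the vectors $Y-z$ are not all parallel. The minimizer $z(t)$ is therefore unique and smooth in $t$. The map $\Upsilon:=(Y-z(t))/|Y-z(t)|$ has zero mean, since the gradient vanishes at $z(t)$.
\end{proof}

\subsection{Proof of Proposition~\ref{vib}}
We use the coordinates of Section~\ref{chart} with $X_*=\bar X$, and we write $\bar n$, $\bar V$ for the normal and the normal velocity of $\bar X$. The volume of $F(\bar X+\eta\bar n)$ is a smooth function of $\eta$, whose differential at $0$ is $\int\eta\,{\rm d}s$. By the implicit function theorem, for any small $\eta$ there is a unique small constant $\mathsf m(t,\eta)$ such that $\eta+\mathsf m(t,\eta)$ gives the same volume as $\bar X$, and it depends smoothly on $(t,\eta)$.

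\medskip
\emph{Step 1. Preparation of the target.} Let $(\eta^{\rm f},\psi^{\rm f})$ be the free solution starting from $(0,\bar\psi(0))$, given by Proposition~\ref{stab}~(ii). For small $\tau>0$, put $\eta:=\beta(t/\tau)\eta^{\rm f}$ and replace the target by
\[
\bar X+\big(\eta+\mathsf m(t,\eta)\big)\bar n,\qquad\bar\psi+\beta(t/\tau)(\psi^{\rm f}-\bar\psi).
\]
The new target has constant volume. It is a free solution on $[0,\tau]$, where $\mathsf m$ vanishes. It tends to the old target in $C^0([0,T];C^k)$ as $\tau\to0$. The system is invariant under $(t,\psi)\mapsto(T-t,-\psi)$, so the same can be done near $T$. From now on we assume that $(\bar X,\bar\psi)$ is a free solution outside a compact interval $I_0\subset(0,T)$.

\medskip
\emph{Step 2. Choice of the vibration.} The error
\[
R:=\partial_t\bar\psi+h_{\bar X}(t,m,d\bar\psi)
\]
vanishes for $t\notin I_0$. Take $C_0>\max|R|$ and $\vartheta\in C_c^\infty((0,T))$ equal to $1$ on $I_0$. Apply Lemma~\ref{bal} to $\mu_t=\sqrt{R+C_0}\,{\rm d}s$ and define
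\[
a=(a_1,a_2):=2\vartheta(t)\sqrt{R+C_0}\;\Upsilon .
\]
Then $\int a\,{\rm d}s=0$ and $\frac14|a|^2=R+C_0\vartheta^2$. Consequently the function $\psi^0:=\bar\psi+C_0\int_0^t\vartheta^2$ satisfies
\begin{equation}\label{avg}
\partial_t\psi^0+h_{\bar X}(t,m,d\psi^0)-\tfrac14|a|^2=0 .
\end{equation}
For small $\rho>0$ we set $\tau:=t/\rho$ and
\[
X^\rho:=\bar X+\big(\eta^\rho+\mathsf m(t,\eta^\rho)\big)\bar n,\qquad\eta^\rho:=\rho\,(a_1\sin\tau+a_2\cos\tau).
\]
This curve has constant volume, it equals $\bar X$ when $\vartheta(t)=0$, and it tends to $\bar X$ in $C^0([0,T];C^k)$ for every $k$. Since $a$ has zero mean, $\mathsf m(t,\eta^\rho)$ is $\rho^2$ times a smooth function of $(t,\tau,\rho)$, periodic in $\tau$.

\medskip
\emph{Step 3. Averaging.} It follows that $h_{X^\rho}$ is a smooth function of $(t,\tau,\rho,m,p)$, periodic in $\tau$. At $\rho=0$ the embedding is $\bar X$, and its velocity is $\partial_t\bar X+\alpha\bar n$ with $\alpha:=a_1\cos\tau-a_2\sin\tau$. Thus the value of this function at $\rho=0$ is
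\[
h_{\bar X}-\bar V\alpha-\tfrac12\alpha^2 .
\]
The oscillating part does not depend on $p$, and the mean of $\frac12\alpha^2$ over a period is $\frac14|a|^2$. Hence
\[
q(t,\tau,m):=\int_0^\tau\big(\bar V\alpha+\tfrac12\alpha^2-\tfrac14|a|^2\big)\,{\rm d}\tau'
\]
is periodic in $\tau$. The function $\psi^\rho=\psi'+\rho\,q(t,t/\rho,m)$ solves \eqref{HJ} for $X^\rho$ if and only if
\begin{equation}\label{pert}
\partial_t\psi'+h_{\bar X}(t,m,d\psi')-\tfrac14|a|^2+\rho\,h'(t,t/\rho,\rho,m,d\psi')=0,
\end{equation}
where $h'$ is smooth and periodic in its second argument.

As $\rho\to0$, the Hamiltonian of \eqref{pert} tends to that of \eqref{avg} together with all its derivatives in $(m,p)$, uniformly in $t$ and locally uniformly in $p$. So the characteristics issued from the graph of $d\bar\psi(0)$ converge, together with all their derivatives with respect to the starting point. In the limit they sweep out the graphs of $d\psi^0(t)$. For small $\rho$ their projection on $M$ therefore remains a diffeomorphism for all $t\in[0,T]$. By the method of characteristics, \eqref{pert} has a smooth solution on $[0,T]$ with initial value $\bar\psi(0)$, and $\psi^\rho\to\psi^0$ in $\X^0(M)$. Near $t=0$ we have $(X^\rho,\psi^\rho)=(\bar X,\bar\psi)$, so the defect vanishes there.

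\medskip
\emph{Step 4. Switching off.} Choose $t_1<T$ such that $\vartheta=0$ on $[t_1,T]$. On this interval $X^\rho=\bar X$ and $(\bar X,\psi^0)$ is a free solution. The functions $\psi^\rho$ and $\psi^0$ solve the same equation there, so their time derivatives converge too. Hence the defect $w^\rho=N(\psi^0-\psi^\rho)$ tends to $0$ in $C^1([t_1,T];C^\infty(M))$. By Lemma~\ref{equiv}, $(\bar X,\psi^\rho)$ is a virtual solution on $[t_1,T]$ with virtual control $\theta^\rho:=r\beta_0(r)\,w^\rho(t,m)$, and $\theta^\rho\to0$.

Let $\vartheta_1(t)$ be smooth, equal to $1$ near $t_1$ and to $0$ near $T$. We apply Proposition~\ref{stab}~(iii) on $[t_1,T]$, near the free solution $(0,\psi^0)$. For small $\rho$ it gives a virtual solution with virtual control $\vartheta_1\theta^\rho$ and initial value $(0,\psi^\rho(t_1))$, which tends to $(0,\psi^0)$ as $\rho\to0$. By uniqueness it coincides with $(0,\psi^\rho)$ near $t_1$. It satisfies \eqref{HJ}, it has constant volume, and its defect vanishes near $T$. We use it in place of $(X^\rho,\psi^\rho)$ on $[t_1,T]$. For small $\rho$ the resulting curve has all the required properties. \qed

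\section{Proof of the existence part of Theorem~\ref{main}}\label{sec-ex}

Let $(X_*,\psi_*)$ be the curve given by Proposition~\ref{vib}, and let $w$ be its defect. This curve is fixed from now on. It suffices to approximate it, with the same initial value, by true solutions. We use the coordinates of Section~\ref{chart} attached to $X_*$. The notation $O(\delta^\infty)$ means that each of the norms $|\cdot|_k$ is bounded by every power of $\delta$ as $\delta\to0$.

\subsection{A virtual control which is harmonic near the surface}
We use the device of almost analytic extensions, as in \cite{HW}. In the tube, $\Delta$ is the sum of $\partial_r^2$ and of terms containing at most one derivative in $r$. So there is a unique formal series $rw+\sum_{i\geq2}r^iw_i(t,m)$ whose Laplacian vanishes. By Borel's lemma it is the Taylor series of a smooth function $\theta^0$, supported in the tube and vanishing for $t$ near $0$ and $T$. By Lemma~\ref{equiv}, $y^0:=(0,\psi_*)$ solves \eqref{zak} with virtual control $\theta^0$.

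The function $\Delta\theta^0$ vanishes to infinite order at $r=0$, and hence $\beta(r/4\delta)\Delta\theta^0=O(\delta^\infty)$. With $\Delta_{\mathcal K}^{-1}$ the inverse of the Dirichlet Laplacian in $\mathcal K$, we set
\[
\theta_\delta:=\theta^0-\Delta_{\mathcal K}^{-1}\big(\beta(r/4\delta)\,\Delta\theta^0\big).
\]
This function is harmonic in $\{|r|<4\delta\}$, it vanishes whenever $\theta^0(t,\cdot)$ does, and
\begin{equation}\label{flat}
\theta_\delta-\theta^0=O(\delta^\infty).
\end{equation}

\subsection{Moving the control to the wall}
The next lemma is a Runge theorem, proved by the classical duality argument.

\begin{lemma}\label{runge}
Fix $t_0\in[0,T]$ and $\delta<r_0/8$. Let $\mathcal T:=\{|r(t_0,\cdot)|\leq3\delta\}$ and $F^+:=F_*(t_0)\cup\{|r(t_0,\cdot)|<4\delta\}$. Let $\mathcal V$ be the space of functions $v\in C^\infty(\overline{F^+})$ which are harmonic in $F^+$ and satisfy $\partial_nv|_\Gamma\in C_c^\infty(\Sigma)$. Every function which is harmonic near $\mathcal T$ is a uniform limit on $\mathcal T$ of elements of $\mathcal V$.
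\end{lemma}

\begin{proof}
Let $\mu$ be a signed measure on $\mathcal T$ which annihilates $\mathcal V$, and let $S^+:=\{r=4\delta\}$. Solve
\[
-\Delta z=\mu\ \text{ in }F^+,\qquad\partial_nz=0\ \text{ on }\Gamma,\qquad z=0\ \text{ on }S^+ .
\]
The function $z$ is smooth away from $\mathcal T$. For $v\in\mathcal V$, Green's formula gives
\[
0=\int v\,{\rm d}\mu=\int_\Gamma z\,\partial_nv\,{\rm d}s-\int_{S^+}v\,\partial_nz\,{\rm d}s .
\]
The data $\partial_nv|_\Gamma\in C_c^\infty(\Sigma)$ and $v|_{S^+}\in C^\infty(S^+)$ can be chosen freely. So both Cauchy data of $z$ vanish on $\Sigma$ and on $S^+$. The set $F^+\setminus\mathcal T$ consists of the connected set $F_*(t_0)\setminus\mathcal T$, which borders $\Sigma$, and of collars which border $S^+$. By unique continuation $z$ is supported in $\mathcal T$. Therefore $\mu=-\Delta z$ annihilates every function which is harmonic near $\mathcal T$, and the Hahn--Banach theorem concludes.
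\end{proof}

Fix $\delta$. Each $t_0$ has a compact neighbourhood $I$ in $[0,T]$, which we take to be an interval, such that for $t\in I$:
\begin{itemize}
\item $\theta_\delta(t)$ is harmonic in a fixed neighbourhood of $\mathcal T$;
\item the set $\{|r(t,\cdot)|\leq2\delta\}$ stays in a fixed compact subset of the interior of $\mathcal T$;
\item $F_*(t)\subset F^+$.
\end{itemize}
By Lemma~\ref{runge}, $t\mapsto\theta_\delta(t)|_{\mathcal T}$ is a $C^1$ curve in the closure of $\mathcal V$ in $C^0(\mathcal T)$. It is thus a limit, in $C^1(I;C^0(\mathcal T))$, of polynomials in $t$ with coefficients in $\mathcal V$. By the interior estimates for harmonic functions, all the space derivatives converge as well on $\{|r|\leq2\delta\}$.

We cover $[0,T]$ by finitely many such intervals and glue the approximations by a partition of unity in time, which is chosen before the accuracy. We also multiply by a fixed function of $C_c^\infty((0,T))$ which equals $1$ whenever $\theta^0(t,\cdot)\neq0$. This gives a smooth function $\theta_\delta^\sharp$ with the following properties.
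\begin{enumerate}[(a)]
\item $\theta_\delta^\sharp(t)$ is harmonic in $F_*(t)\cup\{|r|\leq2\delta\}$.
\item $g_\delta^\sharp:=\partial_n\theta_\delta^\sharp|_\Gamma$ has compact support in $(0,T)$ and takes its values in a finite dimensional subspace of $C_c^\infty(\Sigma)$.
\item On $\{|r|\leq2\delta\}$, the derivatives of $\theta_\delta^\sharp-\theta_\delta$ of order at most $1$ in time and at most $1/\delta$ in space are bounded by $\delta^{1/\delta}$.
\end{enumerate}
Far from the surface we have no bound on $\theta_\delta^\sharp$, and we shall not need one.

\subsection{Conclusion}
Consider the virtual control
\[
\hat\theta_\delta:=\theta_\delta+\beta(r/\delta)\,(\theta_\delta^\sharp-\theta_\delta).
\]
By \eqref{flat} and (c), we have $\hat\theta_\delta-\theta^0=O(\delta^\infty)$. For small $\delta$, Proposition~\ref{stab}~(iii) gives a smooth virtual solution $y_\delta=(\eta_\delta,\psi_\delta)$ on $[0,T]$, with initial value $y^0(0)$, such that
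\[
y_\delta-y^0=O(\delta^\infty).
\]
In particular $\|\eta_\delta\|_\infty<\delta$ for small $\delta$. The surface therefore stays in the region $\{|r|<\delta\}$, where $\hat\theta_\delta=\theta_\delta^\sharp$. By (a), the function $\theta_\delta^\sharp(t)$ is harmonic in the whole of the corresponding fluid domain. Lemma~\ref{true} now shows that $y_\delta$ is a true solution, with control
\[
g=g_\delta^\sharp-\Big(\int_\Gamma g_\delta^\sharp\,{\rm d}s\Big)g_* .
\]
By (b), this control belongs to $C_c^\infty((0,T);\mathcal E)$ for a finite dimensional subspace $\mathcal E$ of $\mathcal C$. It remains to take $\delta$ small and to add to the potential the function of time from Proposition~\ref{vib}. This proves the first part of Theorem~\ref{main}, with $2\varepsilon$ in place of the arbitrary number $\varepsilon$. \qed

\section{Proof of the uniqueness part of Theorem~\ref{main} and of the other statements}\label{sec-un}

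Let $X_*$ be the surface motion of a smooth solution. For $g\in\mathcal Y:=C^1([0,T];L^2(\Gamma))$, consider the harmonic function in $F_*(t)\cup\{|r|<r_0\}$ which vanishes on $\{r=r_0\}$ and has Neumann data $g(t)$ on $\Gamma$. Let $\theta_g$ be its product with $\beta_0(r)$, extended by zero. By interior elliptic regularity, $g\mapsto\theta_g$ is linear and continuous from $\mathcal Y$ to $\X^1(\mathcal K)$. By Lemma~\ref{true}, if $g$ is smooth with zero mean, the true solutions with $c=0$ and $\|\eta\|_\infty<r_1$ are exactly the solutions of \eqref{zak} with virtual control $\theta_g$.

\subsection{Uniqueness}
Consider two smooth solutions with the same control and the same initial state, and let $X_*$ be the first surface motion. Let $t_0$ be the largest time up to which the states agree, and suppose that $t_0<T$. For $t$ close to $t_0$, the second surface is a small normal graph over the first. We normalize both potentials so that $c=0$ and so that they agree at $t_0$. Proposition~\ref{stab}~(i) then shows that the states agree slightly beyond $t_0$, which is a contradiction. This proves the second part of Theorem~\ref{main}. The argument applies to any smooth control on $\Gamma$ with zero mean. \qed

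\subsection{Proof of Theorem~\ref{noexact}}
We use a compactness argument of the type introduced by Ball, Marsden and Slemrod \cite{BMS}. Let $\mathcal G$ be the set of smooth controls with zero mean for which a smooth solution exists on $[0,T]$ and ends with the surface $S_1$. Take $g_0\in\mathcal G$ and use its solution as the reference motion. By Proposition~\ref{stab}~(iii), there is a closed ball $\mathcal B$ of $\mathcal Y$, centred at $g_0$, on which \eqref{zak} with virtual control $\theta_g$ has a solution, and $g\mapsto\psi(T)$ is continuous from $\mathcal B$ to $C^\infty(M)$. For $g\in\mathcal B\cap\mathcal G$ this is the true solution, by uniqueness, and $\eta(T)=0$.

Since $\mathcal Y$ is separable, countably many of these balls cover $\mathcal G$. Bounded subsets of $C^2([0,T]\times\Gamma)$ are relatively compact in $\mathcal Y$. Hence the reachable functions $\psi_1$, additive constants included, lie in a countable union of compact subsets of $C^\infty(S_1)$. Compact subsets of an infinite dimensional Fr\'echet space are nowhere dense. \qed

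\subsection{Proof of Corollary~\ref{cor-ex}}
In this geometry, \cite[Theorem 1.1]{ABH} reads as follows. Given a time and a non-empty open set $\omega$, there are $s$ and $\varepsilon_0>0$ such that any two states of norm less than $\varepsilon_0$ in $H^{s+1/2}(\T)\times H^s(\T)$, with elevations of zero mean, are joined in that time by means of a pressure supported in $\omega$ and continuous in time with values in $H^s(\T)$. We use it with the time $T/3$.

Let $(\eta_0,\psi_0)$ be the initial elevation and potential. Apply Theorem~\ref{main} on $[0,T/3]$ to the target $(1-3t/T)(\eta_0,\psi_0)$, with $k$ large and $\varepsilon$ small. The state at time $T/3$ is a graph, it has zero mean because the volume is conserved, and its norm is less than $\varepsilon_0$. By reversibility, the final state is reached on $[2T/3,T]$ from another such state. These two small states are joined by the theorem just quoted. \qed

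\section{Some extra comments}\label{sec-com}

\noindent
\textbf{Exact tracking.}
Unlike a rigid body, a free boundary cannot in general follow a prescribed motion exactly, even when $\psi$ is left free. Take $U=\mathsf gx_d$ and a fluid at rest under the plane $\{x_d=0\}$. Suppose that an open piece $\mathcal O$ of this plane remains part of $S(t)$ for all $t$. On $\mathcal O$ we have $V=0$ and, by \eqref{ber}, the horizontal velocity $v$ satisfies $\partial_tv+v\cdot\nabla v=0$ with $v(0)=0$. Hence $\nabla\phi=0$ on $\mathcal O$. By unique continuation the whole fluid stays at rest. So a compactly supported bump can be raised with any accuracy, but never exactly.

\medskip\noindent
\textbf{The role of the assumptions.}
The positivity of $\sigma$ is used only in Section~\ref{sec-stab}. Without surface tension, the Cauchy problem in $C^\infty$ requires the Taylor sign condition, which the vibrations of Section~\ref{sec-vib} violate. We have also used that the flow is irrotational, so that the large velocities created far from the surface transport nothing, and that the free boundary does not meet the wall. We do not know the answer to the following questions.

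\begin{OpenP}
Are pure gravity waves approximately controllable from the wall in large time, by solutions which satisfy the Taylor sign condition? Does Theorem~\ref{main} extend to flows with vorticity, or to tanks with a contact line?
\end{OpenP}

\end{document}
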